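\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,booktabs}
\usepackage[numbers,sort&compress]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbf R}
\newcommand{\Exp}{\mathbf E}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\suc}{\mathrm{succ}}
\newcommand{\info}{\mathrm{info}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}

\title{The Trade-off Between Rounds and Efficiency\\ in Unit-Demand Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much welfare can be recovered in $k$ rounds of bidding when $n$
unit-demand agents compete for $n$ items, that is, how well a maximum bipartite
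matching can be approximated. For every fixed $k$ we determine the optimal ratio
up to a factor $O(\log n)$. With one bid per agent per round it is $n^{1/e_k}$,
where $e_2=4$, $e_3=17/3$, $e_4=97/13$, and $e_k/k$ tends to a constant near
$1.74$. The result has two parts. In the first, we give an ascending auction
that speeds up price discovery by pricing only a random subset of the items. It
improves the exponent $1/(k+1)$ of Dobzinski, Nisan and Oren for every $k\ge2$.
In the second, agents may send arbitrary messages, and we prove a matching lower
bound, which improves the exponent $1/5^{k+1}$ of Alon, Nisan, Raz and Weinstein.
Both parts extend to polynomially many bids per agent. They also close the gap
left open by Mehra, Mukhopadhyay and Shah for demand queries.
\end{abstract}

\section{Introduction.}

An iterative auction lets agents report a small part of their preferences, see
how the market responds, and decide what to report next. Rounds are costly, so
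a designer needs to know how much efficiency each one buys. The basic test case,
introduced by \citet{DNO}, is a matching market. There are $n$ agents and $n$
items, each agent wants one item from a private set of acceptable items, and in
each round every agent sends a short public message. The goal is to satisfy as
many agents as possible.

The two ends of this problem are understood. One round gives an approximation
ratio of about $\sqrt n$, and a constant ratio takes $\Theta(\log n/\log\log n)$
rounds \citep{DNO,BO,MMS}. In between, the exponent has not been known for any
fixed $k\ge2$. The best auction has ratio $O(n^{1/(k+1)})$ \citep{DNO}. The best
lower bounds are $\Omega(n^{1/5^{k+1}})$ for general messages \citep{ANRW} and
$\Omega(n^{1/(2k)})$ for demand queries \citep{MMS}.

In this paper we find the exponent, and show that it is the same in both models.
Our approach resembles a principle that \citet{ALT} developed for combinatorial
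auctions: prices with fewer degrees of freedom are discovered faster, but may
support less welfare. They vary the degree of the price function. In a matching
market the prices are already linear, and we lower the dimension by listing only a
random fraction of the items. This forfeits most of the optimal welfare at the
outset. In return, the same number of bids is spent on far fewer prices, and
each round learns more about each of them.

Our auction picks the dimension at random from a short list, and the analysis
plays the dimensions against each other. If a large, slow market fails to find
a good matching, then it has exposed a small set of items that attracts most of
the demand. The existence of that set implies that every smaller market gets
past it quickly. This leads to a recursion, whose solution is the exponent. The
same recursion describes a random market on which no protocol does better,
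whatever the form of its messages. Table~\ref{tab:exponents} gives the first few
values.

\begin{table}[t]
\centering
\begin{tabular}{lcccc}
\toprule
 & $k=2$ & $k=3$ & $k=4$ & large $k$\\
\midrule
Previous upper bound \citep{DNO} & $1/3$ & $1/4$ & $1/5$ & $1/(k+1)$\\
Previous lower bound, demand queries \citep{MMS} & $1/4$ & $1/6$ & $1/8$ & $1/(2k)$\\
Previous lower bound, any messages \citep{ANRW} & $5^{-3}$ & $5^{-4}$ & $5^{-5}$ & $5^{-(k+1)}$\\
\midrule
This paper, tight in both models & $1/4$ & $3/17$ & $13/97$ & $\approx 1/(1.74\,k)$\\
\bottomrule
\end{tabular}
\caption{Exponent of $n$ in the approximation ratio, for $k$ rounds and
polylogarithmically many bits per agent.}
\label{tab:exponents}
\end{table}

The paper proceeds as follows. Section~\ref{sec:model} defines the market and
the two models of communication. Section~\ref{sec:exponent} defines the exponent
and computes it. The main results are in Sections~\ref{sec:auction}
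and~\ref{sec:lower}, which give the auction and the lower bound.
Section~\ref{sec:conclusion} concludes. The main text outlines the arguments,
and the appendices contain complete proofs.

\paragraph{Related work}
Ascending auctions for unit-demand agents go back to \citet{DGS}. The study of
their communication rounds is due to \citet{DNO}, and \citet{ANRW} proved the
lower bound for several rounds quoted above. \citet{BO} showed that a constant
ratio in $k$ rounds needs $\Omega(n^{1+1/k}/k^4)$ bits. \citet{Assadi} studies
the analogous question for subadditive agents. When rounds are unlimited, two
parties can find an exact matching with nearly linear communication
\citep{Blikstad}.

\citet{Nisan} introduced the demand query model for matching. The work closest
to ours is that of \citet{MMS}. For $O(n^{1+\delta})$ demand queries per round,
they place the optimal ratio between $\Omega(n^{(1-k\delta)/(2k)}/k)$ and
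$O(n^{(1-k\delta)/(k+1)}/k)$, and leave the gap open. They show that their upper
bound is tight for the greedy auction of \citet{DNO}, and point to correlated
queries as a possible source of improvement. Our auction is that greedy auction,
run on a common random sample of the items. Our hard instance modifies their
random graph with hidden layers. In their graph all dense layers have the same
expected size, and in ours the sizes grow with depth.

Several of our tools are standard. That greedy matching on sampled edges leaves
a sparse graph is the basis of \citep{LMSV,DNO}. The reduction to a single item
is the direct-sum method of information complexity \citep{CSWY,BJKS}, and a
round-by-round analysis of a single coordinate also underlies the bound of
\citet{BO}. For inequalities between divergences, see \citet{Topsoe}.
\citet{ALT} study a similar trade-off between price dimension and speed, which they
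liken to that between bias and variance. We do not use their subgradient bounds.

\section{The formal model.}
\label{sec:model}

There are $n$ agents and $n$ items. Agent $i$ privately knows a set $\Gamma(i)$
of acceptable items. An \emph{allocation} gives each agent at most one item and
each item to at most one agent. Its \emph{welfare} is the number of agents who
receive an acceptable item. We write $\OPT$ for the largest welfare, which is
the size of a maximum matching. As in the work cited above, agents follow the
protocol, and we do not consider incentives. We study two forms of interaction.

\begin{description}
\item[Demand queries] A query specifies an agent and an ordering of the items.
  The agent names her first acceptable item in that ordering, if there is one.
  In each round the auctioneer asks a batch of queries, which may depend on his
  coins and on the answers from earlier rounds.

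\item[Arbitrary messages] In each round the agents simultaneously write
  messages on a public board. A message may depend on the agent's own set, on
  the board from earlier rounds, and on public or private coins. Its length is
  determined by the earlier board and the public coins. The \emph{cost} of the
  protocol is the largest total number of bits written.
\end{description}

\noindent
After $k$ rounds the auctioneer chooses an allocation from what he has seen. He
may assign unacceptable items, which contribute nothing. A protocol has
\emph{ratio} $\alpha$ if its expected welfare is at least $\OPT/\alpha$ on every
instance. A demand query is answered with $\lceil\log_2(n+1)\rceil$ bits, so the
second model simulates the first.

\paragraph{Notation}
The number of rounds $k\ge2$ is fixed throughout, and constants in $O(\cdot)$
and $\Omega(\cdot)$ depend only on $k$. Mutual information is measured in nats.

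\section{Dimension and speed.}
\label{sec:exponent}

Both of our bounds are governed by one function, which we define first and
interpret afterwards.

\begin{proposition}\label{prop:h}
There is a unique continuous nondecreasing function $h:\R\to[0,\infty)$ that
vanishes on $(-\infty,k]$ and has the following property. For every $y\ge k$, if
$b=h(y)$ and $y_k=y$, then the numbers $y_{k-1},\dots,y_0$ defined by
\begin{equation}\label{eq:rec}
  y_r-y_{r-1}=1+b-h(y_r)\qquad(r=k,\dots,1)
\end{equation}
end at $y_0=0$. On $[k,\infty)$ the function $h$ is strictly increasing, and
$h(y)\ge(y-k)/(k-1)$, with equality exactly when $y\le k+1$.
\end{proposition}

For $b\ge0$ let $D(b)$ be the largest $y$ with $h(y)=b$, and let
$0=y_0(b)<\dots<y_k(b)=D(b)$ be the solution of~\eqref{eq:rec}. Each step of
this sequence has length between $1$ and $1+b$, and the last has length $1$.

Now fix a budget of $n^\delta$ bids per agent per round, with $0\le\delta<1/k$.
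(A constant ratio is possible at $\delta=1/k$ \citep{MMS}.) As $u$ goes from $0$
to $1$, the quantity $(1-u)/(u+D(u))$ decreases continuously and strictly from
$1/k$ to $0$. So there are unique $u\in(0,1]$ and $a=a(k,\delta)$ with
\begin{equation}\label{eq:exponent}
  \delta=\frac{1-u}{u+D(u)},\qquad a=\frac{u}{u+D(u)}.
\end{equation}
We will show that $n^a$ is the optimal ratio. It is convenient to work in the
base $B=n^{a+\delta}$, so that
\begin{equation}\label{eq:base}
  n^a=B^u,\qquad n^\delta=B^{1-u},\qquad n=B^{u+D(u)}.
\end{equation}

Here is the informal meaning of~\eqref{eq:rec}. Say that an auction is at depth
$y$ when a typical agent has about $B^{D(u)-y}$ acceptable items that bidding
has not yet reached. On a hard instance, about $nB^{h(y)-u}$ items lie at depth
$y$. An auction that lists a fraction $B^{-b}$ of the items has $nB^{1-u}$ bids
per round to spend on $nB^{h(y)-u-b}$ of these. That is $B^{1+b-h(y)}$ bids per
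item, and it advances the depth by $1+b-h(y)$. After $k$ rounds the auction is
at depth $D(b)$, where it finds only $nB^{-u}$ listed items. The function $h$
is thus the profile that holds every dimension to the same welfare.

Only finitely many dimensions matter. Let $\cB$ be the smallest set that
contains $u$ and is closed under the maps $b\mapsto h(y_r(b))$, $0\le r\le k$.
Then $0\in\cB\subseteq[0,u]$. A new positive value $b'$ obtained from $b$ has
$k<D(b')\le D(b)-1$, and $D(u)\le2k-1$ by Proposition~\ref{prop:h}. Hence
$|\cB|\le k^k$.

The case of one bid per agent is $\delta=0$. Then $u=1$ and $a=1/e_k$, where
$e_k=1+D(1)$.

\begin{proposition}\label{prop:values}
We have $e_2=4$, $e_3=17/3$ and $e_4=97/13$. For all $k\ge2$,
\[
  \gamma(k-1)+1\le e_k\le\gamma k+1,
\]
where $\gamma=\psi(1)\in(3/2,2)$ and $\psi$ is the unique continuous solution on
$[0,1]$ of
\[
  \psi(b)=1+\int_0^b\frac{\psi(v)}{(1+b-v)^2}\,dv.
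\]
\end{proposition}

\noindent
Numerically, $\gamma\approx1.74$. For general $\delta$, the bounds
$k<D(u)\le k+(k-1)u$ rearrange to
\[
  \frac{1-k\delta}{2k}\le a(k,\delta)<\frac{1-k\delta}{k+1},
\]
with equality on the left exactly when $u\le1/(k-1)$, that is, when
$\delta\ge(k-2)/k^2$. So the upper bound of \citet{MMS} is never tight in this
range, and their lower bound has the right exponent only when the budget is
large enough.

\section{Iterative auction.}
\label{sec:auction}

\begin{figure}[t]
\begin{framed}
\noindent
Draw $b$ uniformly from $\cB$. List each item independently with probability
$B^{-b}$.\\
Listed items start at price $1/2$, and all others at price $3/2$.\\
For round $r=1,\dots,k$, do:
\begin{enumerate}
\item The current prices are announced.
\item Each agent submits a sequence of $s=\lceil n^\delta\rceil$ bids, drawn
  independently and uniformly from her acceptable items of price $1/2$. If she
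  has no such item, she does not bid.
\item The auctioneer forms a new provisional allocation. He takes the agents in
  a fixed order, and gives each the first item in her sequence that has not
  been given out in this round, if there is one.
\item The price of every item given out in this round rises to $3/2$.
\end{enumerate}
Output the largest of the $k$ provisional allocations.
\end{framed}
\caption{Sampled clock auction.}
\label{fig:auction}
\end{figure}

The auction is given in Figure~\ref{fig:auction}. An acceptable item has value
$1$, so every bid is a best response to the prices. A bid is obtained with one
demand query, by putting the items of price $1/2$ first, in random order, and
ignoring any other answer. Only about $nB^{-b}$ coordinates of the price vector
can ever move. At $b=0$ we recover the greedy auction of \citet{DNO}, with the
minor difference that all agents take part in every round.

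\begin{theorem}\label{thm:upper}
For every $k\ge2$ and $0\le\delta<1/k$, the sampled clock auction asks each
agent $\lceil n^\delta\rceil$ demand queries in each of $k$ rounds, and has
ratio $O(n^{a(k,\delta)})$.
\end{theorem}

For example, with two rounds and one bid per agent, $\cB=\{0,1\}$. The
auctioneer flips a coin, and lists either all of the items or about $n^{3/4}$ of
them. This alone improves the ratio from $n^{1/3}$ to $n^{1/4}$.

The proof reveals whether an item is listed only when a bid reaches it. Such an
item is called \emph{inspected}. An auction with parameter $b$ inspects $B^b$
items, on average, for each one it gives out. If its welfare is low, it
therefore inspects few items. We show that in this case, after $r$ rounds, a
typical agent has far fewer than $B^{D(u)-y_r(b)}$ uninspected acceptable items.
To get from round $r-1$ to round $r$, we split these items according to whether
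an independent auction with parameter $h(y_r(b))$ would inspect them. The ones
it would inspect form a small set, and bidding thins out a small set quickly.
The others are few, by induction on the parameter. At $b=u$ and $r=k$ a typical
agent has no uninspected item left. Then nearly all items of an optimal matching
have been inspected, which contradicts the low welfare.

\section{Arbitrary messages.}
\label{sec:lower}

An agent who is not limited to bids could send hashes of her set, or weak
evidence about many items at once. The next result shows that this does not
improve the exponent. It limits only the total number of bits, so the protocol
may divide its budget among agents and rounds as it likes.

\begin{theorem}\label{thm:lower}
For every $k\ge2$, $0\le\delta<1/k$ and $K\ge1$, every randomized $k$-round
protocol of cost at most $Kn^{1+\delta}$ has ratio $\Omega(n^{a(k,\delta)}/K)$.
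\end{theorem}

In the hard instance each item has a hidden depth $y$, drawn with probability
about $B^{h(y)-u}$. Each agent then finds the item acceptable with probability
about $B^{-y-h(y)}$. Shallow items are rare and popular, and they hide the deep
items, which carry most of the welfare.

The proof reduces to a market with one item. In a \emph{single-item protocol},
agent $i$ holds a bit $x_i$. In each of $k$ rounds, given the bits and the
board, the agents write independent messages from finite sets. The law of agent
$i$'s message depends only on $x_i$ and the board. The final board determines
one agent. When the bits are independent and equal to $1$ with probability
$\rho$, let $\suc(\rho)$ be the probability that this agent's bit is $1$, and
let $\info(\rho)$ be the mutual information between the bits and the final
board.

\begin{proposition}\label{prop:single}
Let $1/8\ge\rho_0\ge\rho_1\ge\dots\ge\rho_k>0$, with $\rho_1\ln n\le1$. Every
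$k$-round single-item protocol satisfies
\[
  \suc(\rho_k)=O\Big(\frac1n+\rho_k+
  \sum_{r=1}^k\frac{\rho_r}{\rho_{r-1}}\,\info(\rho_{r-1})\Big).
\]
\end{proposition}

To see why, think of a protocol that simply polls agents. To find an interested
agent at density $\rho_k$, it must poll about $1/\rho_k$ of them. So in some
round $r$ it polls more than $1/\rho_r$ agents, having polled only about
$1/\rho_{r-1}$ before. At that moment it cannot rule out density $\rho_{r-1}$,
and at that density the round reveals about $\rho_{r-1}/\rho_r$ units of
information. For general messages, the proof replaces the number of polled
agents by a sum of divergences weighted by likelihood ratios. The events of
interest have polynomially small probability, so we compare densities through a
pointwise bound on the likelihood ratio.

Together, the two theorems give the trade-off.

\begin{corollary}\label{cor:tight}
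Fix $k\ge2$ and $0\le\delta<1/k$. With $\Theta(n^{1+\delta})$ demand queries per
round, or with $\Theta(n^\delta\log n)$ bits per agent per round, the optimal
$k$-round ratio lies between $\Omega(n^{a(k,\delta)}/\log n)$ and
$O(n^{a(k,\delta)})$. With polylogarithmically many bits per agent, it is
$n^{1/e_k}$ up to polylogarithmic factors.
\end{corollary}

\section{Conclusion.}
\label{sec:conclusion}

We determined the exponent of the best approximation ratio in matching markets,
for every fixed number of rounds and every polynomial budget of bids. It is
attained by an ascending item-price auction, and arbitrary messages do not
improve it. The one addition to the greedy auction is a random choice of how
many prices to discover. The trade-off between price dimension and speed
therefore accounts for the optimal rate in this market.

Several questions remain. Our bounds differ by a factor $O(\log n)$, and we have
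not optimized their dependence on $k$. The auction relies on a public random
sample, so the exponent could be different with only private coins, or with
none. It would also be interesting to know the exponent when each acceptable
pair is known to both of its members. The inputs are then dependent, and our
reduction to a single item does not apply.

\appendix

\section{Deferred proofs.}
\label{sec:proofs}

We prove the results in the order in which they were stated. The proofs use
three auxiliary lemmas, which are given in Appendix~\ref{sec:lemmas}.

\begin{proof}[Proof of Proposition~\ref{prop:h}]
For any nondecreasing $h$, the recursion~\eqref{eq:rec} with $b=h(y)$ gives
$y_{k-1}=y-1$, and then $y_{r-1}\le y_r-1$ for all $r$. So the condition at $y$
involves only $h(y)$ and the values of $h$ on $(-\infty,y-1]$. It holds at
$y=k$, where $y_r=r$.

Suppose that $h$ has been constructed on $(-\infty,m]$ for an integer $m\ge k$,
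and put $\bar h(z)=h(\min\{z,m\})$. For $y\in[k,m+1]$ and $b\ge0$, define
\[
  z_{k-1}=y-1,\qquad z_{r-1}=z_r+\bar h(z_r)-1-b\qquad(r=k-1,\dots,1).
\]
Since $k\ge2$, the number $z_0$ is continuous in $(y,b)$, strictly increasing in
$y$, and strictly decreasing in $b$, with limit $-\infty$. At $b=0$ it is at
least $y-k\ge0$. So $z_0=0$ has a unique root $b(y)$, which is continuous and
strictly increasing in $y$. On $[k,m]$ it equals $h(y)$. For $y\in(m,m+1]$ we
have $b(y)\ge h(m)$, so all $z_r$ are at most $y-1\le m$, where $\bar h=h$.
Hence $h(y)=b(y)$ is a valid extension, and it is the only one.

Summing~\eqref{eq:rec} gives
\begin{equation}\label{eq:sum}
  (k-1)\,h(y)=y-k+\sum_{r=1}^{k-1}h(y_r).
\end{equation}
The last sum is nonnegative, and it vanishes exactly when $y_{k-1}=y-1\le k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:values}]
On $[k,k+1]$ we have $h(y)=(y-k)/(k-1)$. On $[k+1,k+2]$ we have $y_{k-2}\le k$,
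so~\eqref{eq:sum} gives
\[
  h(y)=\frac{y-k}{k-1}+\frac{y-k-1}{(k-1)^2}.
\]
Thus $D(1)=3$ for $k=2$, and $D(1)=14/3$ for $k=3$. For $k=4$ and $b=1$ we
solve~\eqref{eq:rec} forwards, which is possible because $y+h(y)$ is strictly
increasing. We get $y_1=2$, $y_2=4$, $y_3=71/13$ (where $h=7/13$), and
$y_4=84/13$.

For the general bound, fix $b\in[0,1]$ and let $w(y)=1/(1+b-h(y))$ on
$[0,D(b)]$. By~\eqref{eq:rec}, $k=\sum_r(y_r-y_{r-1})\,w(y_r)$. The function $w$
increases from $1/(1+b)$ to $1$, and the steps have length at most $1+b$.
Therefore
\[
  k-1\le\int_0^{D(b)}w(y)\,dy\le k.
\]
Define $(\cK f)(b)=\int_0^bf(v)(1+b-v)^{-2}\,dv$. Since
$w(y)=1-\int_{h(y)}^b(1+b-v)^{-2}\,dv$, exchanging the order of integration
shows that the integral above equals $D(b)-(\cK D)(b)$. The operator $\cK$ is
positive and has norm $1/2$ on the continuous functions on $[0,1]$. So
$(\mathrm{Id}-\cK)^{-1}=\sum_{j\ge0}\cK^j$ is positive, and it maps the constant
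function $1$ to $\psi$. Applying it gives $(k-1)\psi\le D\le k\psi$.

Finally, $1\le\psi\le2$, and $\psi$ is continuous with $\psi(0)=1$ and
$\psi(b)>1$ for $b>0$. Hence $\gamma=1+(\cK\psi)(1)$ lies strictly between $3/2$
and $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Suppose that no constant works for some $k$. Then there is a sequence of values
of $\delta$ and of instances, with $\mu=\OPT\ge1$, on which the expected welfare
is $o(\mu B^{-u})$. All limits below are along this sequence, and $Z=o_P(f)$
means that $Z/f\to0$ in probability. The argument has at most $(k+1)k^k$ steps,
so its estimates hold uniformly over $b\in\cB$ and $r$.

Run the auction once for each $b\in\cB$, independently, in the way described
before Lemma~\ref{lem:inspect}. Let $U_b^r$ be the set of uninspected items in
run $b$ after $r$ rounds. Let $J_b$ be the set of items that run $b$ ever
inspects, which is the complement of $U_b^k$. Since $|\cB|\le k^k$, each run
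gives out $o(\mu B^{-u})$ items in expectation, over all of its rounds. By
Lemma~\ref{lem:inspect},
\begin{equation}\label{eq:few}
  \Exp|J_b|=o(\mu B^{b-u}).
\end{equation}
Fix a maximum matching, and let $i$ be a uniformly random one of its $\mu$
agents, independent of the runs. The probability that $i$ receives an item in
any run is $o(1)$. We claim that
\begin{equation}\label{eq:depth}
  |\Gamma(i)\cap U_b^r|=o_P\big(B^{D(u)-y_r(b)}\big)
  \qquad(b\in\cB,\ 0\le r\le k).
\end{equation}

For $r=0$, we must show that $|\Gamma(i)|=o_P(z)$, where
$z=B^{D(u)}=nB^{-u}$. By~\eqref{eq:few}, $|J_0|=o_P(z)$. So in the first round
of run $0$, agent $i$ is $z$-blocked, in the sense of Lemma~\ref{lem:progress},
with probability $1-o(1)$. That lemma, with $R$ the set of all items, gives
\[
  \Exp\big[\one[i\text{ is $z$-blocked}]\cdot|\Gamma(i)\cap U_0^1|\big]
  \le\frac{z}{s\mu}\,\Exp|J_0|=o(z).
\]
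Hence $|\Gamma(i)|\le|J_0|+|\Gamma(i)\cap U_0^1|=o_P(z)$.

For $r\ge1$ we use induction on $b\in\cB$ in increasing order, and for each $b$
induction on $r$. Write $y_r=y_r(b)$, and put
\[
  b'=h(y_r)\in\cB,\qquad z=B^{D(u)-y_{r-1}-b}.
\]
Note that $b'\le b$. Every item given out in round $r$ of run $b$ is a listed
item of $U_b^{r-1}$. Given $i$ and the first $r-1$ rounds, the expected number
of listed items in $\Gamma(i)\cap U_b^{r-1}$ is
$B^{-b}|\Gamma(i)\cap U_b^{r-1}|$, by Lemma~\ref{lem:inspect}. This is $o_P(z)$
by induction. By Markov's inequality, $i$ is $z$-blocked in round $r$ with
probability $1-o(1)$.

If $b'=b$, let $R$ be the set of all items. If $b'<b$, let $R=J_{b'}$, which is
independent of run $b$. In both cases, every item of $R$ that run $b$ inspects
belongs to $J_{b'}$. Apply Lemma~\ref{lem:progress} conditionally on $R$. With
$s\ge B^{1-u}$, \eqref{eq:few} and~\eqref{eq:rec}, we get
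\begin{align*}
  \Exp\big[\one[i\text{ is $z$-blocked}]\cdot|\Gamma(i)\cap R\cap U_b^r|\big]
  &\le\frac{z}{s\mu}\,\Exp|J_{b'}|\\
  &=o\big(B^{D(u)-y_{r-1}-b-1+b'}\big)=o\big(B^{D(u)-y_r}\big).
\end{align*}
It remains to count the items of $\Gamma(i)$ outside $R$. If $b'=b$, there are
none. Otherwise they form $\Gamma(i)\cap U_{b'}^k$, which has size
$o_P(B^{D(u)-D(b')})$ by induction. Since $h(y_r)=b'$, we have $D(b')\ge y_r$.
This proves~\eqref{eq:depth}.

At $b=u$ and $r=k$, the claim says that $\Gamma(i)\cap U_u^k$ is empty with
probability $1-o(1)$. In that event the item matched to $i$ lies in $J_u$. So
$\Exp|J_u|\ge(1-o(1))\mu$, which contradicts~\eqref{eq:few}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We use Proposition~\ref{prop:single}, which is proved next. Since
$u+D(u)\le2k$, we have $B\ge n^{1/(2k)}$. Every ratio is at least $1$, so we may
assume that $n$ is large enough that $B\ge\ln n$.

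\emph{The instance.} Let $\cY=\{y_r(b):b\in\cB,\ 0\le r\le k\}$, a set of $O(1)$
depths. Each item $j$ independently draws a depth $\theta_j\in\cY$. A depth
$y\ne D(u)$ has probability $\pi(y)=B^{h(y)-u}/|\cY|$, and the depth $D(u)$ has
the remaining probability. Since $h\le u$ on $\cY$,
\begin{equation}\label{eq:pi}
  B^{h(y)-u}/|\cY|\le\pi(y)\le B^{h(y)-u}\qquad(y\in\cY).
\end{equation}
Let $X_{ij}$ indicate that $j\in\Gamma(i)$. Given $\theta$, these bits are
independent, and $X_{ij}=1$ with probability $\rho(\theta_j)$, where
\[
  \rho(y)=B^{-y-h(y)}/8.
\]
By~\eqref{eq:base}, $\rho(D(u))=1/(8n)$. Consider the graph of acceptable pairs
on the items of depth $D(u)$. A given pair is an isolated edge of this graph
with probability at least $\pi(D(u))\cdot\frac1{8n}\cdot\frac34$. So
$\Exp[\OPT]=\Omega(n)$. It now suffices to show that the expected welfare is
$O(KnB^{-u})$. For this we may fix all coins of the protocol.

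\emph{Reduction to one item.} Let $\Pi$ be the final board, and $X_j$ the $j$th
column of $X$. The columns are independent given $\theta$, so
\begin{equation}\label{eq:directsum}
  \sum_jI(X_j;\Pi\mid\theta)\le I(X;\Pi\mid\theta)\le H(\Pi)\le Kn^{1+\delta}.
\end{equation}
Fix $j$ and the depths $\theta_{-j}$ of the other items. Regard $X_{ij}$ as the
bit of agent $i$, and the rest of her row as private randomness. A given partial
board arises exactly when each row lies in some set determined by that board.
So, given the bits and the board, the rows remain independent, and the law of
row $i$ depends only on $X_{ij}$ and the board. We thus obtain a single-item
protocol, whose description does not depend on $\theta_j$. It selects the agent
who receives $j$, or agent $1$ if $j$ is not allocated.

Let $S(y)$ and $F(y)$ be the averages of $\suc(\rho(y))$ and $\info(\rho(y))$
for this protocol, over a uniform $j$ and over $\theta_{-j}$. The expected
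welfare is at most $n\sum_y\pi(y)S(y)$. By~\eqref{eq:directsum},
$\sum_y\pi(y)F(y)\le KB^{1-u}$, and then~\eqref{eq:pi} gives
\begin{equation}\label{eq:F}
  F(y)=O\big(KB^{1-h(y)}\big)\qquad(y\in\cY).
\end{equation}

\emph{The contribution of each depth.} We show that $S(y)=O(KB^{-h(y)})$ for all
$y\in\cY$. With~\eqref{eq:pi}, this completes the proof. It is trivial if
$h(y)=0$. Otherwise $b=h(y)$ belongs to $\cB$ and $y=D(b)$, so all the depths
$y_r=y_r(b)$ belong to $\cY$. The densities $\rho_r=\rho(y_r)$ satisfy the
hypotheses of Proposition~\ref{prop:single}, because $\rho_1\le1/B$.
By~\eqref{eq:rec},
\[
  \rho_r/\rho_{r-1}=B^{h(y_{r-1})-1-b}.
\]
Averaging the proposition over $j$ and $\theta_{-j}$, and using~\eqref{eq:F}, we
get
\[
  S(y)=O\Big(\frac1n+\rho_k+\sum_{r=1}^kB^{h(y_{r-1})-1-b}\,F(y_{r-1})\Big)
  =O(KB^{-b}),
\]
since $1/n$ and $\rho_k$ are both at most $B^{-b}$.
\end{proof}

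\begin{proof}[Proof of Proposition~\ref{prop:single}]
Add a round $k+1$, in which the selected agent writes her bit and the others
write a constant. The quantity $\info$ still refers to the first $k$ rounds.
Let $P_\rho$ be the law of the board at density $\rho$. Write $P_0$ and $\Exp_0$
for the case in which all bits are zero.

\emph{Likelihood ratios.} Given the board after round $r-1$, let $Q_{i,r}^x$ be
the law of agent $i$'s next message when her bit is $x$. Let
$\Delta_{i,r}=\Delta(Q_{i,r}^0,Q_{i,r}^1)\in[0,2]$, as defined in
Lemma~\ref{lem:div}. On a board of positive $P_0$-probability, with messages
$m_{i,t}$, put
\[
  g_{i,r}=\prod_{t\le r}\frac{Q_{i,t}^1(m_{i,t})}{Q_{i,t}^0(m_{i,t})},\qquad
  L_r(\rho)=\prod_i(1-\rho+\rho g_{i,r}),\qquad
  N_r=\sum_ig_{i,r-1}\Delta_{i,r}.
\]
Then $L_r(\rho)$ is the ratio $P_\rho/P_0$ for the board after round $r$. Given
this board, under $P_\rho$, the bits are independent, and bit $i$ equals $1$
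with probability
\[
  \sigma_{i,r}(\rho)=\frac{\rho g_{i,r}}{1-\rho+\rho g_{i,r}}.
\]
The quantity $N_r$ is determined before round $r$. It plays the role of the
number of agents polled in that round.

\emph{Two consequences of small $N_r$.} Condition on the board after round
$r-1$, and write $g=g_{i,r-1}$. Lemma~\ref{lem:div}(a), with $\sigma=g/(1+g)$,
gives
\begin{equation}\label{eq:inverse}
  \Exp_0\Big[\frac{1+g}{1+g_{i,r}}\Big]\le1+g\Delta_{i,r}.
\end{equation}
The messages are independent, so multiplying over $i$ shows that
\[
  W_r=\exp(-N_1-\dots-N_r)\big/L_r(1/2)
\]
is a supermartingale under $P_0$, with $W_0=1$. In particular,
$P_0[W_r>n]\le1/n$.

Next let $\phi(g)=(g-1)^2/(1+g)=g-3+4/(1+g)$, and
$\Phi_r=\sum_i\phi(g_{i,r})\ge0$. Under the same conditioning,
$\Exp_0[g_{i,r}]\le g$. Together with~\eqref{eq:inverse}, this gives
\begin{equation}\label{eq:phi-step}
  \Exp_0[\Phi_r\mid\text{board after round }r-1]\le\Phi_{r-1}+4N_r.
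\end{equation}
We will also use that $2g\le5\phi(g)$ for $g>4$.

\emph{The good events.} For $0\le r\le k$, let $\cA_r$ be the event that the
board after round $r$ has positive $P_0$-probability, and that $N_t\le1/\rho_t$
and $W_t\le n$ for all $1\le t\le r$. Put
\[
  \nu_r=\Exp_0[N_r\one_{\cA_{r-1}}]\quad(1\le r\le k+1),\qquad
  \Lambda=\sum_{r=1}^k\rho_r\nu_r.
\]
By Markov's inequality at the first round of failure,
\begin{equation}\label{eq:fail}
  P_0[\cA_k\text{ fails}]\le\Lambda+k/n.
\end{equation}
Since $\Phi_0=0$ and the events $\cA_r$ decrease, \eqref{eq:phi-step} gives
\begin{equation}\label{eq:phi}
  \Exp_0[\Phi_r\one_{\cA_r}]\le4(\nu_1+\dots+\nu_r).
\end{equation}
For $\rho\le1/2$, the weighted AM--GM inequality gives
$1-\rho+\rho g\ge((1+g)/2)^{2\rho}$. So on $\cA_r$, for $r\ge1$,
\begin{equation}\label{eq:ratio}
  L_r(\rho_r)\ge L_r(1/2)^{2\rho_r}
  \ge\exp\big(-2\rho_r(N_1+\dots+N_r+\ln n)\big)\ge e^{-2k-2}.
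\end{equation}
The final bound also holds for $r=0$, because $L_0=1$.

\emph{Bounding $\Lambda$ by information.} Fix $1\le r\le k$, and let
$\rho=\rho_{r-1}$. Let $G_r$ be the mutual information under $P_\rho$ between
the bits and the messages of round $r$, given the realized board after round
$r-1$. By the chain rule, its expectation under $P_\rho$ is at most
$\info(\rho)$. So~\eqref{eq:ratio} implies
\[
  \Exp_0[G_r\one_{\cA_{r-1}}]\le e^{2k+2}\,\info(\rho).
\]
The agents' (bit, message) pairs are independent given the board, so $G_r$ is a
sum of one term per agent. If $g_{i,r-1}\le4$, then $\rho\le1/8$ gives
$\rho g_{i,r-1}/2\le\sigma_{i,r-1}(\rho)\le1/2$. By Lemma~\ref{lem:div}(c), the
term of such an agent is at least $\rho g_{i,r-1}\Delta_{i,r}/4$. Each of the
other agents contributes at most $2g_{i,r-1}\le5\phi(g_{i,r-1})$ to $N_r$. Thus
$N_r\le4G_r/\rho+5\Phi_{r-1}$. Take expectations on $\cA_{r-1}$,
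use~\eqref{eq:phi}, and multiply by $\rho_r$. Since $\rho_r\le\rho_t$ for $t<r$,
\[
  \rho_r\nu_r\le4e^{2k+2}\,\frac{\rho_r}{\rho_{r-1}}\,\info(\rho_{r-1})
  +20\sum_{t<r}\rho_t\nu_t.
\]
By induction on $r$,
\begin{equation}\label{eq:Lambda}
  \Lambda=O\Big(\sum_{r=1}^k\frac{\rho_r}{\rho_{r-1}}\,\info(\rho_{r-1})\Big).
\end{equation}
In the added round, $N_{k+1}=2g_{i,k}\le8+5\Phi_k$, where $i$ is the selected
agent. So~\eqref{eq:phi} gives $\rho_k\nu_{k+1}\le8\rho_k+20\Lambda$.

\emph{Bounding success by $\Lambda$.} From now on let $\rho=\rho_k$ and
$L_r=L_r(\rho)$, with $L_r=\infty$ on boards of $P_0$-probability zero. Let
$\kappa$ be the first $r\in\{0,\dots,k\}$ at which $L_r>4$ or $\cA_r$ fails, and
let $\kappa=k+1$ if there is none. Apply Lemma~\ref{lem:div}(b) to each agent,
with $\sigma=\sigma_{i,r-1}(\rho)\le2\rho g_{i,r-1}$. This gives
\[
  \Exp_0\big[\sqrt{L_r/L_{r-1}}\bigm|\text{board after round }r-1\big]
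  \ge\prod_i\big(1-\sigma_{i,r-1}(\rho)\Delta_{i,r}/2\big)\ge1-\rho N_r.
\]
On the event $\kappa\ge r$, the event $\cA_{r-1}$ holds and
$\sqrt{L_{r-1}}\le2$. Summing over $r$,
\[
  \Exp_0\big[\sqrt{L_\kappa}\big]\ge1-\eta,\qquad\text{where}\quad
  \eta=2\rho\sum_{r=1}^{k+1}\nu_r\le16\rho+42\Lambda.
\]
Equivalently, $\sum_\tau(\sqrt{P_\rho(\tau)}-\sqrt{P_0(\tau)})^2\le2\eta$, where
$\tau$ ranges over the boards stopped at round $\kappa$. A term with
$P_\rho(\tau)>4P_0(\tau)$ is at least $P_\rho(\tau)/4$. Hence
$P_\rho[L_\kappa>4]\le8\eta$.

If the selected agent's bit is $1$, then $L_{k+1}=\infty$. So on a successful
run, either $L_\kappa>4$, or else $\kappa\le k$, $L_\kappa\le4$ and $\cA_\kappa$
fails. The second event has $P_\rho$-probability at most
$4P_0[\cA_k\text{ fails}]$. By~\eqref{eq:fail},
\[
  \suc(\rho_k)\le8\eta+4(\Lambda+k/n),
\]
and~\eqref{eq:Lambda} completes the proof.
\end{proof}

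\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The upper bounds are Theorem~\ref{thm:upper}, since a bid takes $O(\log n)$
bits. The lower bounds are Theorem~\ref{thm:lower}, with $K=O(\log n)$ for the
first statement, and with $\delta=0$ and $K$ polylogarithmic for the second.
\end{proof}

\section{Technical lemmas.}
\label{sec:lemmas}

The first two lemmas concern one run of the auction, with a fixed parameter $b$.
The third collects the divergence inequalities used in the lower bound.

We generate the run by deferred decisions. Each item has a coin that says
whether it is listed, and the item is \emph{inspected} when this coin is
revealed. A bid of agent $i$ is the first item of price $1/2$ in an independent
uniform ordering of $\Gamma(i)$. At her turn in step~3, we draw her $s$
orderings one at a time, and scan each as follows.
\begin{itemize}
\item An item that is known to be unlisted, or was given out in an earlier
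  round, is skipped.
\item At an item given out earlier in this round, the bid fails, and we move to
  her next ordering. We also move on if the ordering is exhausted.
\item An uninspected item is inspected. If it is listed, she receives it and her
  turn ends. Otherwise the scan continues.
\end{itemize}
The items known to be listed are exactly those that have been given out. So
these cases are exhaustive, and the provisional allocations have the same law as
in Figure~\ref{fig:auction}. The \emph{history} is everything that this
procedure has revealed.

\begin{lemma}\label{lem:inspect}
Given the history at any point, the uninspected items are listed independently,
each with probability $B^{-b}$. The expected number of items inspected in the
run is $B^b$ times the expected number given out.
\end{lemma}

\begin{proof}
The history does not depend on unrevealed coins, which gives the first claim.
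So each inspection gives out an item with conditional probability $B^{-b}$, and
items are given out in no other way.
\end{proof}

\begin{lemma}\label{lem:progress}
Fix a round, a number $z>0$, and a set $R$ of items. Call an agent
\emph{$z$-blocked} if she receives no item in this round, and at most $z$ of her
acceptable items are given out in this round before her turn. Let $J$ be the set
of items inspected in this round, and $U$ the set of uninspected items at its
end. Then
\[
  \Exp\sum_{i\ z\text{-blocked}}|\Gamma(i)\cap R\cap U|
  \le\frac zs\,\Exp|R\cap J|.
\]
\end{lemma}

\begin{proof}
Fix an agent $i$ and an item $j\in\Gamma(i)\cap R$. We show that
\begin{equation}\label{eq:pair}
  \Pr[i\text{ is $z$-blocked and }j\in U]
  \le\frac zs\Pr[j\text{ is inspected at $i$'s turn in this round}].
\end{equation}
Summing over $i$ and $j$ proves the lemma, because an item is inspected at most
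once.

Condition on the history before $i$'s turn. Let $T$ be the set of her acceptable
items that have been given out in this round. We may assume that $|T|\le z$ and
that $j$ is uninspected, since otherwise the event on the left cannot occur.
Condition also on the coins of all uninspected items other than $j$, and let $V$
be the set of those that are listed and acceptable to $i$. Put $m=|T|+|V|+1$ and
$q=|T|/m$.

In each of her $s$ orderings, call the first element of $T\cup V\cup\{j\}$ the
leader. The leaders are independent and uniform. A leader in $T$ makes the bid
fail before $j$ is reached. A leader in $V$ gives her an item. If the leader is
$j$, then the scan reaches $j$. So she ends her turn with no item, and with $j$
uninspected, with probability $q^s$. She inspects $j$ with probability
\[
  \frac{1+q+\dots+q^{s-1}}m\ge\frac{s\,q^{s-1}}m,
\]
where $q^0=1$. Since $q^s=|T|\,q^{s-1}/m\le z\,q^{s-1}/m$, this
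proves~\eqref{eq:pair}.
\end{proof}

\begin{lemma}\label{lem:div}
Let $Q^0$ and $Q^1$ be distributions on a finite set, let $0\le\sigma<1$, and
put $Q=(1-\sigma)Q^0+\sigma Q^1$. Define
\[
  \Delta=\Delta(Q^0,Q^1)=\sum_m\frac{(Q^0(m)-Q^1(m))^2}{Q^0(m)+Q^1(m)}\in[0,2],
\]
where terms with denominator zero are omitted, here and below. Then:
\begin{enumerate}
\item[(a)] $\sum_mQ^0(m)^2/Q(m)\le1+\sigma\Delta/(1-\sigma)$.
\item[(b)] $\sum_m\sqrt{Q^0(m)Q(m)}\ge1-\sigma\Delta/2$.
\item[(c)] If a bit $x$ equals $1$ with probability $\sigma\le1/2$, and $M$ is
  drawn from $Q^x$, then $I(x;M)\ge\sigma\Delta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three statements are trivial at $\sigma=0$, so let $\sigma>0$.

(a) The sum equals $1+\sum(Q^0-Q)^2/Q=1+\sigma^2\sum(Q^0-Q^1)^2/Q$. Now use
$Q\ge\sigma(1-\sigma)(Q^0+Q^1)$.

(b) By concavity of the square root, the sum is at least
$1-\sigma+\sigma\sum\sqrt{Q^0Q^1}$. Moreover,
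\[
  2-2\sum\sqrt{Q^0Q^1}=\sum\frac{(Q^0-Q^1)^2}{(\sqrt{Q^0}+\sqrt{Q^1})^2}\le\Delta.
\]

(c) Mutual information is concave in $\sigma$ and vanishes at $\sigma=0$, so it
suffices to treat $\sigma=1/2$. Then $I(x;M)$ is the expected Kullback--Leibler
divergence of the posterior of $x$ from a fair bit. By Pinsker's inequality,
\[
  I(x;M)\ge\sum\frac{Q^0+Q^1}2\cdot2\Big(\frac{Q^1}{Q^0+Q^1}-\frac12\Big)^2
  =\frac\Delta4.\qedhere
\]
\end{proof}

\end{document}
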